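\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{geometry}
\def\RR{\mathbb R}
\def\ZZ{\mathbb Z}
\def\CC{\mathcal C}
\def\div{\operatorname{div}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\renewcommand{\theassumption}{(A\arabic{assumption})}

\title{Stable solutions of semilinear elliptic equations in periodic media:\\
uniform estimates and a Liouville theorem up to dimension ten}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study stable solutions of $-\div(a\nabla u)=f(u)$, where the coefficient $a$ is periodic and only measurable, and $f$ is any nonnegative, nondecreasing, convex function. We prove that the critical dimensions are those of the Laplacian. Entire stable solutions that are bounded below are constant if $d\leq 10$. Above the scale of the period, H\"older estimates hold if $d\leq 9$, and the endpoint $BMO$ and Morrey estimates hold if $d\geq 10$, with constants independent of $f$ and of the period. The proof rests on a homogenization error estimate that is uniform in the nonlinearity, and extends to an abstract class of coefficients. In contrast with the case of the Laplacian, these results are false for nonconvex $f$, in every dimension $d\geq 3$.
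\end{abstract}

\tableofcontents

\section{Introduction}

Stable solutions of $-\Delta u=f(u)$, with $f\geq 0$, obey two sharp dimensional thresholds. They satisfy H\"older estimates independent of $f$ up to dimension $9$, by the theorem of Cabr\'e, Figalli, Ros-Oton and Serra \cite{CFRS} that answered a question of Brezis \cite{Brezis}. They satisfy a one-sided Liouville theorem up to dimension $10$, by a theorem of Dupaigne and Farina \cite{DF}. Both proofs differentiate the equation along translations and dilations.

This article settles the question of whether these thresholds persist in a periodic medium, where neither symmetry is available. The answer is positive for convex nonlinearities, which form the class considered by Brezis. It is negative if convexity is dropped.

The equation under study is
\begin{equation}\label{eq:main}
-\div\left(a\nabla u\right)=f(u)\quad\text{in }\Omega\subset\RR^d,\qquad d\geq 3 .
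\end{equation}
The matrix $a$ is measurable and symmetric, and, for some $\mu\in\,]0,1]$,
\begin{equation}\label{eq:ell}
\forall x\in\RR^d,\ \forall \xi\in\RR^d,\qquad \mu|\xi|^2\leq a(x)\xi\cdot\xi\leq\mu^{-1}|\xi|^2 .
\end{equation}
We denote by $\CC$ the set of convex nondecreasing functions $f:\RR\to[0,+\infty[$, and by $f'$ the left derivative. A \emph{stable solution} in $\Omega$ is a weak solution $u\in H^1_{\rm loc}(\Omega)\cap L^\infty_{\rm loc}(\Omega)$ of \eqref{eq:main} such that
\begin{equation}\label{eq:stable}
\int f'(u)\,\varphi^2\leq\int a\nabla\varphi\cdot\nabla\varphi
\quad\text{for all compactly supported }\varphi\in H^1(\Omega).
\end{equation}
Unless otherwise stated, it is understood that $f\in\CC$. We write $B_r=B(0,r)$, and we measure oscillations by
\[
\omega(u;x,r)=\inf_{c\in\RR}\fint_{B(x,r)}|u-c|,\qquad \omega(u;r)=\omega(u;0,r).
\]

\subsection{The case of regular coefficients}

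For the Laplacian, boundedness of stable solutions was obtained by Crandall and Rabinowitz \cite{CR} for model nonlinearities and $d\leq 9$, by Nedev \cite{Nedev} for convex nonlinearities and $d\leq 3$, and by Cabr\'e \cite{Cabre4} for $d\leq 4$. The optimal dimension was reached in \cite{CFRS}. We use the following two facts from that work.

\begin{theorem}[{\cite[Theorem 1.2 and Lemma 2.1]{CFRS}}]\label{th:cfrs}
Let $v\in C^2(B_1)$ be a stable solution of $-\Delta v=g(v)$, where $g$ is smooth and nonnegative.
\begin{enumerate}
\item If $d\leq 9$, there exist $\alpha_0\in\,]0,1[$ and $C$, depending only on $d$, such that
\[
\|v\|_{C^{0,\alpha_0}(B_{1/2})}\leq C\|v\|_{L^1(B_1)} .
\]
\item In any dimension, for all Lipschitz $\eta$ with compact support in $B_1$,
\begin{equation}\label{eq:cfrs}
\int \bigl((d-2)\eta+2x\cdot\nabla\eta\bigr)\eta|\nabla v|^2-2(x\cdot\nabla v)\nabla v\cdot\nabla(\eta^2)-(x\cdot\nabla v)^2|\nabla\eta|^2\leq 0 .
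\end{equation}
\end{enumerate}
\end{theorem}

The Liouville theorem of \cite{DF} follows from the first assertion if $d\leq 9$. The dimension $d=10$ is critical and requires a separate argument. For $d\geq 10$, the endpoint $BMO$ and Morrey estimates are due to Peng, Zhang and Zhou \cite{PZZ}. We refer to \cite{Dupaigne,CabreSurvey} for surveys, and to \cite{FF} for recent results on singular sets.

For variable coefficients, the closest result is that of Erneta \cite{Erneta}, who extended the H\"older estimate to operators with a Lipschitz leading coefficient. The constant there depends on $\|\nabla a\|_{L^\infty}$. This gives no bound uniform in $\varepsilon$ for the coefficient $a(x/\varepsilon)$, and no Liouville theorem. To our knowledge, both questions were open in the optimal range of dimensions, even for smooth periodic coefficients.

For linear equations, estimates uniform in $\varepsilon$ go back to Avellaneda and Lin \cite{AL}. They were extended to random coefficients in \cite{AS,GNO}, and to local defects and an abstract setting in \cite{BJL}. One approximates the solution, at each scale, by a solution of the homogenized equation. Two difficulties arise here. First, rescaling changes $f$, so that the approximation has to be uniform over the whole class $\CC$, and it has to preserve stability. Second, the usual iteration loses an arbitrarily small part of the exponent, and for $d=10$ the exponent is zero.

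\subsection{The periodic case, with or without a defect}

We assume in this subsection that
\begin{equation}\label{eq:per}
a=a^{per}+\widetilde a,\qquad a^{per}\text{ is $\ZZ^d$-periodic},\qquad \widetilde a\in L^q(\RR^d)\ \text{ for some }q\in[1,+\infty[,
\end{equation}
where $a$ and $a^{per}$ are measurable, symmetric, and satisfy \eqref{eq:ell}. We fix an exponent $\alpha$ as follows:
\begin{equation}\label{eq:alpha}
\alpha\in\,]0,\alpha_0[\quad\text{if }d\leq 9,\qquad\qquad \alpha=2+\sqrt{d-1}-\frac d2\quad\text{if }d\geq 10 .
\end{equation}
Thus $\alpha=0$ if $d=10$, and $\alpha<0$ if $d\geq 11$.

\begin{theorem}[\textbf{Periodic media}]\label{th:per}
Assume \eqref{eq:per}. Let $\varepsilon>0$ and $f\in\CC$, and let $u$ be a stable solution of $-\div\left(a\left(\frac x\varepsilon\right)\nabla u\right)=f(u)$ in $\Omega$.
\begin{enumerate}
\item If $B(x,R)\subset\Omega$ and $\varepsilon\leq r\leq R$, then
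\begin{equation}\label{eq:decay}
\omega(u;x,r)\leq C\left(\frac rR\right)^{\alpha}\omega(u;x,R).
\end{equation}
\item If $d\leq 9$, $\Omega=B_1$ and $a$ is uniformly continuous, then
\begin{equation}\label{eq:holder}
\|u\|_{C^{0,\alpha}(B_{1/2})}\leq C\|u\|_{L^1(B_1)} .
\end{equation}
\item If $d\leq 10$, $\Omega=\RR^d$ and $u$ is bounded below, then $u$ is constant.
\end{enumerate}
The constants $C$ depend only on $a$ and $\alpha$.
\end{theorem}

The dimensions $9$ and $10$, and the value of $\alpha$ for $d\geq 10$, are optimal already for the Laplacian, with exponential and power nonlinearities (see \cite{CFRS,DF,PZZ}).

The results of \cite{CFRS,DF,Erneta} quoted above require only $f\geq 0$. One might therefore take convexity for a technical assumption. This is not so.

\begin{theorem}[\textbf{Convexity is needed}]\label{th:counter}
For every $d\geq 3$, there exist a smooth, positive, periodic scalar coefficient $a$ and a smooth nondecreasing function $f:\RR\to[0,1]$ such that \eqref{eq:main} has a smooth solution in $\RR^d$ that satisfies \eqref{eq:stable} and $0<u\leq C(1+|x|)^{2-d}$. In particular, the three assertions of Theorem~\ref{th:per} fail for nonnegative nondecreasing nonlinearities.
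\end{theorem}

\subsection{An abstract setting}

Periodicity enters our proofs through a single quantity, which concerns the \emph{linear} equation. In the sequel, $a^*$ always denotes a constant symmetric matrix satisfying \eqref{eq:ell}, and
\[
L=-\div(a\nabla\cdot),\qquad L_*=-\div(a^*\nabla\cdot).
\]

\begin{definition}\label{def:delta}
Given $F$ and $h$, let $w$ and $w^*$ solve
\begin{equation}\label{eq:linear}
Lw=L_*w^*=F\ \text{ in }B_1,\qquad w=w^*=h\ \text{ on }\partial B_1 .
\end{equation}
The homogenization error $\delta(a,a^*)$ is the supremum of $\|w-w^*\|_{L^\infty(B_1)}$ over all data such that $\|F\|_{L^\infty(B_1)}+\|h\|_{C^2(\overline B_1)}\leq 1$. We also set $\delta_a(r)=\inf_{a^*}\delta\bigl(a(r\,\cdot),a^*\bigr)$.
\end{definition}

We consider three assumptions. The first one is in force throughout.

\begin{assumption}\label{A1}
The coefficient $a$ is measurable, symmetric, and satisfies \eqref{eq:ell}.
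\end{assumption}

The second one expresses that the medium homogenizes.

\begin{assumption}\label{A2}
$\delta_a(r)\to 0$ as $r\to+\infty$.
\end{assumption}

The third one adds a rate, which may be arbitrarily slow among powers.

\begin{assumption}\label{A3}
There exist $a^*$, $\nu>0$ and $C_*$ such that $\delta\bigl(a(r\,\cdot),a^*\bigr)\leq C_*r^{-\nu}$ for all $r\geq 1$.
\end{assumption}

\begin{theorem}[\textbf{Abstract setting}]\label{th:abs}
Assume \ref{A1}, let $\alpha$ be as in \eqref{eq:alpha}, and let $u$ be a stable solution of \eqref{eq:main} in $B_R$, with $f\in\CC$.
\begin{enumerate}
\item Let $d\leq 9$. There exist $\delta_0>0$ and $C$, depending only on $d,\mu,\alpha$, such that, if $0<r\leq R$ and $\delta_a\leq\delta_0$ on $[r,R]$, then
\begin{equation}\label{eq:decayabs}
\omega(u;r)\leq C\left(\frac rR\right)^\alpha\omega(u;R).
\end{equation}
\item Let $d\geq 10$ and assume \ref{A3}. Then \eqref{eq:decayabs} holds for $1\leq r\leq R$, with $C$ depending only on $d,\mu,\nu,C_*$.
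\item Assume either $d\leq 9$ and \ref{A2}, or $d=10$ and \ref{A3}. Then every stable solution in $\RR^d$ that is bounded below is constant.
\end{enumerate}
\end{theorem}

\begin{remark}
Assumption \ref{A2} holds almost surely for stationary ergodic coefficients (see Section~\ref{sec:remarks}). The Liouville theorem is thus valid in all such media if $d\leq 9$. We do not know whether it remains valid there for $d=10$ without a rate.
\end{remark}

The article proceeds as follows. Section~\ref{sec:prelim} gathers linear facts and relates our assumptions to $H$-convergence and correctors. In Section~\ref{sec:energy}, we show that stable solutions satisfy the same Caccioppoli inequality as solutions of $Lu=0$, for any measurable coefficient. In Section~\ref{sec:approx}, we approximate a stable solution by a stable solution of a constant-coefficient equation, with an error that is a power of $\delta(a,a^*)$. Section~\ref{sec:proofs} contains the proofs of Theorems~\ref{th:abs}, \ref{th:per} and \ref{th:counter}. For $d\geq 10$ we do not iterate an oscillation estimate. We glue together the inequalities \eqref{eq:cfrs} satisfied by the successive approximations, over longer and longer ranges of scales.

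\section{Preliminaries}\label{sec:prelim}

In Sections~\ref{sec:prelim} to \ref{sec:approx}, constants $C$ and exponents $\gamma>0$ depend only on $d$ and $\mu$.

\subsection{Linear estimates}

We use the following classical results, for which we refer to \cite[Chapter 8]{GT}. If $w\geq 0$ and $Lw\geq 0$ in $B(x,4r/3)$, the weak Harnack inequality and a covering argument give
\begin{equation}\label{eq:harnack}
\fint_{B(x,r)}w\leq C\inf_{B(x,r)}w .
\end{equation}
If $Lw\leq 0$ in $B(x,2r)$, then
\begin{equation}\label{eq:sub}
\sup_{B(x,r)}w\leq C\fint_{B(x,2r)}|w| .
\end{equation}
We fix an exponent $\beta=\beta(d,\mu)\in\,]0,1[$ for the interior and global De Giorgi--Nash estimates. The function $w$ of Definition~\ref{def:delta} is then bounded in $C^{0,\beta}(\overline B_1)$. By Meyers' theorem \cite{Meyers}, it is also bounded in $W^{1,2+\gamma}(B_1)$.

Two elementary properties of $\omega$ will be used repeatedly:
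\begin{equation}\label{eq:trivial}
\omega(u;r)\leq\left(\frac Rr\right)^d\omega(u;R)\ \text{ if }r\leq R,\qquad
|\omega(u;r)-\omega(v;r)|\leq\fint_{B_r}|u-v| .
\end{equation}
Finally, if $u$ is a stable solution, then $c_1u(x_0+r\,\cdot)+c_2$, with $c_1>0$, is a stable solution for the coefficient $a(x_0+r\,\cdot)$ and another nonlinearity in $\CC$.

\subsection{Remarks on the assumptions}\label{sec:remarks}

\begin{lemma}\label{lm:delta}
Let all the coefficients below satisfy \ref{A1}.
\begin{enumerate}
\item If $a_k$ $H$-converges to $a^*$ in $B_1$, then $\delta(a_k,a^*)\to 0$.
\item $|\delta(a_1,a^*)-\delta(a_2,a^*)|\leq C\|a_1-a_2\|_{L^1(B_1)}^\gamma$.
\item Assume that there exist functions $\chi_i\in H^1(B_1)$ and skew-symmetric matrices $\sigma_i\in H^1(B_1)$, $1\leq i\leq d$, such that
\[
a(e_i+\nabla\chi_i)-a^*e_i=\div\sigma_i,\qquad \|\chi_i\|_{L^2(B_1)}+\|\sigma_i\|_{L^2(B_1)}\leq\eta,
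\]
where $(\div\sigma_i)_j=\sum_k\partial_k\sigma_{ijk}$. Then $\delta(a,a^*)\leq C\eta^\gamma$.
\item If $\delta(a,a^*)\leq\delta$ with $\delta\in\,]0,1]$, the solutions of \eqref{eq:linear} satisfy
\[
\|w-w^*\|_{L^\infty(B_1)}\leq C\delta^{\beta/3}\left(\|F\|_{L^\infty(B_1)}+\|h\|_{C^{0,\beta}(\overline B_1)}\right).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For Assertion 1, take data $(F_k,h_k)$ that almost attain the supremum. Along a subsequence, $F_k$ converges in $H^{-1}$ and $h_k$ in $C^1$. Then $w_k$ and $w_k^*$ have the same weak limit in $H^1$. Both sequences are bounded in $C^{0,\beta}(\overline B_1)$, so that $w_k-w_k^*\to 0$ uniformly.

In Assertions 2 and 3, it is enough to bound the difference of the solutions in $L^2$, and to interpolate with the bound in $C^{0,\beta}(\overline B_1)$. For Assertion 2, we have $\|\nabla(w_1-w_2)\|_{L^2}\leq C\|(a_1-a_2)\nabla w_2\|_{L^2}$, and we conclude with the H\"older inequality and Meyers' estimate.

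For Assertion 3, we may assume $\eta\leq 1$. We use the classical equation for the two-scale remainder (see \cite{JKO,GNO,BJL}). If $\psi\in C_c^\infty(B_1;\RR^d)$, the function $z=w-w^*-\sum_i\chi_i\psi_i\in H^1_0(B_1)$ satisfies
\[
Lz=\div\Bigl((a-a^*)(\nabla w^*-\psi)+\sum_i(\chi_ia-\sigma_i)\nabla\psi_i\Bigr),
\]
because $\div(\psi_i\div\sigma_i)=-\div(\sigma_i\nabla\psi_i)$. Since $\nabla w^*$ is bounded in $C^{0,1/2}(\overline B_1)$, for any $s\in\,]0,1]$ we can choose $\psi$ with $|\psi|\leq C$, $|\nabla\psi|\leq C/s$ and $\|\nabla w^*-\psi\|_{L^2}\leq C\sqrt s$. Hence $\|w-w^*\|_{L^2}\leq C(\sqrt s+\eta/s)$, and we take $s=\eta^{2/3}$.

For Assertion 4, normalize the data, extend $h$, and mollify it at scale $s=\delta^{1/3}$. The mollified function has $C^2$ norm at most $Cs^{-2}$. By the maximum principle, mollification changes $w$ and $w^*$ by at most $Cs^\beta$. The total error is at most $C(s^\beta+\delta s^{-2})$.
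\end{proof}

By Assertion 1, Assumption \ref{A2} holds as soon as $a(r\,\cdot)$ $H$-converges to a constant matrix when $r\to+\infty$. This covers almost periodic coefficients and, almost surely, stationary ergodic ones \cite{JKO}. By Assertion 3, Assumption \ref{A3} holds as soon as the correctors and their flux potentials grow at most like a power strictly less than one. This is the type of growth condition used in the abstract setting of \cite{BJL}.

\section{Estimates for measurable coefficients}\label{sec:energy}

Only \ref{A1} is assumed in this section. The energy estimates of \cite{CFRS,Erneta} use $|\nabla u|$ as a test function, which is not possible here. We show instead that the potential $f'(\theta u)$ has a small form bound if $\theta$ is small. Convexity then gives a form bound strictly less than one for $(f(u)-f(0))/u$.

\subsection{A Caccioppoli inequality}

\begin{proposition}\label{pr:cacc}
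If $u\geq 0$ is a stable solution in $B_4$, then $\displaystyle\int_{B_1}|\nabla u|^2\leq C\int_{B_2}u^2$.
\end{proposition}

\begin{proof}
\underline{Step 1: one level set.} We claim that, for $K$ large, for any $t>0$ and any $w\in H^1_0(B_2)$ that vanishes almost everywhere on $\{u\leq Kt\}$,
\begin{equation}\label{eq:level}
f'(t)\int w^2\leq CK^{-2/d}\int|\nabla w|^2+C\int w^2 .
\end{equation}
Testing \eqref{eq:stable} with a bump function gives $\inf_{B(x,\rho)}f'(u)\leq C_0\rho^{-2}$ for $x\in B_2$ and $\rho\leq 1$. If $f'(t)\leq 2C_0$, then \eqref{eq:level} is clear. Otherwise, let $\rho=(2C_0/f'(t))^{1/2}$. Since $f'$ is nondecreasing, we have $\inf_{B(x,\rho)}u\leq t$ for every $x\in B_2$. By \eqref{eq:harnack}, $\fint_{B(x,\rho)}u\leq C_1t$. Hence
\[
\bigl|\{u>Kt\}\cap B(x,\rho)\bigr|\leq\frac{C_1}K|B_\rho|=\frac12|B_{\rho'}|,\qquad \rho'=\left(\frac{2C_1}K\right)^{1/d}\rho .
\]
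If $K\geq 2C_1$, the function $w$, extended by zero, therefore vanishes on at least half of each ball $B(x,\rho')$, $x\in B_2$. We cover $B_2$ by such balls with bounded overlap and apply the Poincar\'e inequality in each of them. This gives $\int w^2\leq C\rho'^2\int|\nabla w|^2$, and \eqref{eq:level} follows.

\medskip
\noindent\underline{Step 2: summation over the levels.} Let $\eta\in C_c^\infty(B_2)$, with $0\leq\eta\leq 1$ and $\eta=1$ in $B_1$. Set
\[
X=\int a\nabla(u\eta)\cdot\nabla(u\eta),\qquad \theta=\frac1{4K},\qquad u_j=\min\left((u-2^j)_+,2^j\right),\quad j\in\ZZ .
\]
We have $\sum_ju_j=u$, hence $\sum_ju_j^2\leq u^2$, and $\sum_j|\nabla u_j|^2\leq|\nabla u|^2$. On the set $\{2^{j+1}<u\leq 2^{j+2}\}$, we have $u\leq 4u_j$ and $\theta u\leq 2^j/K$. We apply \eqref{eq:level} with $w=u_j\eta$ and $t=2^j/K$, and sum over $j$:
\begin{equation}\label{eq:small}
\int f'(\theta u)u^2\eta^2\leq 16\sum_{j\in\ZZ}f'(2^j/K)\int u_j^2\eta^2\leq C_2K^{-2/d}X+C\int_{B_2}u^2 .
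\end{equation}
We fix $K$ such that $C_2K^{-2/d}\leq 1/2$.

\medskip
\noindent\underline{Step 3: use of the equation.} Let $\tau\in H^1_0(B_2)$ solve $L\tau=1$. The variational characterization of $\tau$ gives $\int\tau\geq 1/C$, and the maximum principle gives $u\geq f(0)\tau$. Thus $f(0)\leq C\|u\|_{L^2(B_2)}$. By convexity on $[0,\theta u]$ and on $[\theta u,u]$,
\[
f(u)\leq f(0)+\theta uf'(\theta u)+(1-\theta)uf'(u).
\]
We test \eqref{eq:main} with $u\eta^2$, and then use \eqref{eq:small}, and \eqref{eq:stable} with $\varphi=u\eta$:
\[
X=\int f(u)u\eta^2+\int u^2\,a\nabla\eta\cdot\nabla\eta\leq\frac\theta2X+(1-\theta)X+C\int_{B_2}u^2 .
\]
Since $X$ is finite, the result follows.
\end{proof}

\subsection{$W^{1,p}$ estimates}

We now argue as for linear equations. For the Laplacian, the use of Gehring's lemma at this point was observed by Y.~Zhang, see \cite[Section 6]{CabreQuant}.

\begin{corollary}\label{cor:w1p}
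There exists $p=p(d,\mu)>2$ such that any stable solution in $B_{2r}$ satisfies
\[
r\left(\fint_{B_r}|\nabla u|^p\right)^{1/p}+r^2\fint_{B_r}f(u)\leq C\,\omega(u;2r),\qquad r^2\fint_{B_r}f'(u)\leq C .
\]
\end{corollary}

\begin{proof}
Let $B(y,8s)\subset\subset B_{2r}$, $c\in\RR$, and $m=\inf_{B(y,4s)}u$. Clearly $m-c\leq\fint_{B(y,4s)}|u-c|$, and \eqref{eq:sub} applied to $c-u$ gives $c-m\leq C\fint_{B(y,8s)}|u-c|$. Proposition~\ref{pr:cacc}, rescaled and applied to $u-m$, therefore yields
\[
s^2\fint_{B(y,s)}|\nabla u|^2\leq C\fint_{B(y,8s)}|u-c|^2 .
\]
By the Sobolev inequality, $|u-c|$ satisfies on all these balls a weak reverse H\"older inequality with exponents $\frac{2d}{d-2}$ and $2$. In such an inequality the lower exponent may be replaced by $1$, see \cite{IN}. By the Sobolev--Poincar\'e inequality, $|\nabla u|$ satisfies a weak reverse H\"older inequality with exponents $2$ and $\frac{2d}{d+2}$, and Gehring's lemma \cite[Chapter V]{Giaquinta} applies. A covering argument gives the gradient bound, even in $B_{3r/2}$. The other two bounds follow by testing \eqref{eq:main} and \eqref{eq:stable} with a cut-off function.
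\end{proof}

\section{Approximation by the homogenized equation}\label{sec:approx}

The goal of this section is the following result, valid in every dimension.

\begin{proposition}\label{pr:approx}
Assume \ref{A1} and $\delta(a,a^*)\leq\delta$, with $\delta\in\,]0,1]$. Let $u$ be a stable solution of \eqref{eq:main} in $B_8$. There exist a smooth function $g\in\CC$ and a smooth stable solution $v$ of $L_*v=g(v)$ in $B_1$ such that
\begin{equation}\label{eq:approx}
\|u-v\|_{L^1(B_1)}\leq C\delta^\gamma\,\omega(u;8).
\end{equation}
\end{proposition}

\subsection{A coercivity estimate}

Stability in a ball implies a quantitative form of strict stability in a smaller ball, whatever the size of the potential.

\begin{lemma}\label{lm:coercive}
Let $V\in L^\infty(B_4)$ be nonnegative. Assume that the quadratic form
\[
Q(y)=\int a\nabla y\cdot\nabla y-Vy^2
\]
is nonnegative on $H^1_0(B_4)$. Then $\|y\|_{L^1(B_2)}\leq C\,Q(y)^{1/2}$ for all nonnegative $y\in H^1_0(B_2)$.
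\end{lemma}

\begin{proof}
Let $P\in H^1_0(B_4)$ solve $LP=Vy$, and let $\varphi=y-P$. The Cauchy--Schwarz inequality for $Q$ gives
\[
\int a\nabla\varphi\cdot\nabla\varphi=Q(y,\varphi)\leq Q(y)^{1/2}Q(\varphi)^{1/2}\leq Q(y)^{1/2}\left(\int a\nabla\varphi\cdot\nabla\varphi\right)^{1/2}.
\]
Hence $\|y-P\|_{L^2(B_4)}\leq CQ(y)^{1/2}$. Since $y=0$ in $B_3\setminus B_2$, this implies $\inf_{B_3}P\leq CQ(y)^{1/2}$. As $P$ is a nonnegative supersolution, \eqref{eq:harnack} gives $\|P\|_{L^1(B_3)}\leq CQ(y)^{1/2}$. The triangle inequality concludes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{pr:approx}}

Truncating the nonlinearity and passing to minimal solutions is a standard way to approximate stable solutions, see \cite{Dupaigne} and \cite[Section 4]{CFRS}. We make it quantitative, and change the operator along the way.

If $u$ is constant, there is nothing to prove. Otherwise, we may assume that $\omega(u;8)=\fint_{B_8}|u|=1$. We set $V=f'(u)$, so that Lemma~\ref{lm:coercive} applies. By Corollary~\ref{cor:w1p},
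\begin{equation}\label{eq:bounds}
\|u\|_{W^{1,p}(B_4)}+\|f(u)\|_{L^1(B_4)}+\|V\|_{L^1(B_4)}\leq C .
\end{equation}

\medskip
\noindent\underline{Step 1: truncation of the nonlinearity.} Let $K\geq K_0$, where $K_0=K_0(d,\mu)\geq 1$ is large, and let $s=\sup\{t:f'(t)\leq K\}$. Since $f\geq 0$, $f'$ tends to $0$ at $-\infty$, so that $s\in\,]-\infty,+\infty]$. Define $f_K(t)=f(t)$ if $t\leq s$, and $f_K(t)=f(s)+K(t-s)$ if $t>s$. Then $f_K\in\CC$, and
\begin{equation}\label{eq:fK}
f_K'=\min(f',K),\qquad 0\leq f(t)-f_K(t)\leq f'(t)(t-s)_+ .
\end{equation}
We have $V>K$ on $\{u>s\}$, so that $|\{u>s\}\cap B_4|\leq C/K$ by \eqref{eq:bounds}. For $K_0$ large, the H\"older and Poincar\'e inequalities give
\begin{equation}\label{eq:tail}
\|(u-s)_+\|_{H^1(B_4)}\leq CK^{-\gamma_1},\qquad\gamma_1=\frac12-\frac1p .
\end{equation}

Starting from $w_0=u$, solve $Lw_{j+1}=f_K(w_j)$ with $w_{j+1}-u\in H^1_0(B_2)$. This sequence is nonincreasing and bounded below by $\inf_{B_2}u$. Its limit $w$ solves $Lw=f_K(w)$ in $B_2$, and $y=u-w$ is a nonnegative element of $H^1_0(B_2)$. Testing $Ly\leq Lu$ with $y$ gives $\|y\|_{H^1(B_2)}\leq C$. Moreover, \eqref{eq:fK} and convexity imply $Ly\leq Vy+V(u-s)_+$. Let $\eta\in C_c^\infty(B_4)$ be equal to $1$ in $B_2$. By \eqref{eq:stable} and \eqref{eq:tail},
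\[
Q(y)\leq\int V(u-s)_+\,y\leq\left(\int V\eta^2(u-s)_+^2\right)^{1/2}\left(\int Vy^2\right)^{1/2}\leq CK^{-\gamma_1}.
\]
Lemma~\ref{lm:coercive} then yields
\begin{equation}\label{eq:uw}
\|u-w\|_{L^1(B_2)}\leq CK^{-\gamma_1/2}.
\end{equation}

\medskip
\noindent\underline{Step 2: bounds on $w$.} By \eqref{eq:bounds}, $|u|+f(u)\leq C$ at some point of $B_4$. Since $f_K$ is $K$-Lipschitz, it follows that $0\leq f_K(t)\leq CK(1+|t|)$ for all $t$. Thus $|Lw|\leq CK(1+|w|)$, and $\|w\|_{L^2(B_2)}\leq C$. The local boundedness estimate \cite[Theorem 8.17]{GT}, applied in balls of radius $K^{-1/2}/10$, gives $|w|\leq CK^{d/4}$ in $B_{3/2}$. Hence, by the De Giorgi--Nash estimate,
\begin{equation}\label{eq:wbound}
\|f_K(w)\|_{L^\infty(B_1)}+\|w\|_{C^{0,\beta}(\overline B_1)}\leq CK^m,\qquad m=1+\frac d4 .
\end{equation}

\medskip
\noindent\underline{Step 3: construction of $v$.} Let $w^*\in w+H^1_0(B_1)$ solve $L_*w^*=f_K(w)$. By \eqref{eq:wbound} and Assertion 4 of Lemma~\ref{lm:delta}, we have
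\begin{equation}\label{eq:tau}
|w-w^*|\leq\tau\ \text{ in }B_1,\qquad \delta\,\|f_K(w)\|_{L^\infty(B_1)}\leq\tau,\qquad\text{where }\tau=CK^m\delta^{\beta/3}.
\end{equation}
Let $g$ be the convolution of $f_K$ with a smooth probability density supported in $[0,\tau/K]$. Then $g\in\CC$ and $f_K-\tau\leq g\leq f_K$. Since $w^*-\tau\leq w$,
\[
L_*(w^*-\tau)=f_K(w)\geq g(w^*-\tau).
\]
We run the monotone iteration $L_*v_{j+1}=g(v_j)$ in $B_1$, with boundary values $w-\tau$, starting from the $L_*$-harmonic function. It increases to a solution $v$ of $L_*v=g(v)$, which is smooth in $B_1$ and lies below every bounded supersolution with these boundary values. In particular,
\[
v\leq w^*-\tau\leq w .
\]
This solution is stable. Otherwise, $L_*-g'(v)$ has a negative first Dirichlet eigenvalue $\lambda_1$ in $B_1$, with a bounded eigenfunction $\varphi>0$. For small $t>0$,
\[
L_*(v-t\varphi)=g(v)-tg'(v)\varphi+t|\lambda_1|\varphi\geq g(v-t\varphi),
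\]
which contradicts the minimality of $v$.

\medskip
\noindent\underline{Step 4: comparison of $v$ and $w$.} Let $F=f_K(w)-g(v)$. Since $v\leq w\leq u$, we have
\[
0\leq F\leq f_K(w),\qquad F\leq\tau+f_K(w)-f_K(v)\leq\tau+V(w-v).
\]
The function $z^*=w^*-\tau-v\in H^1_0(B_1)$ solves $L_*z^*=F$. Let $z\in H^1_0(B_1)$ solve $Lz=F$. Then $0\leq z\leq CK^m$, and $|z-z^*|\leq\tau$ by Definition~\ref{def:delta} and \eqref{eq:tau}. Therefore
\[
0\leq w-v\leq z^*+2\tau\leq z+3\tau .
\]
Using \eqref{eq:bounds}, we deduce
\[
Q(z)=\int_{B_1}(F-Vz)z\leq\tau\int_{B_1}(1+3V)z\leq C\tau K^m .
\]
Lemma~\ref{lm:coercive}, applied to $z$, and \eqref{eq:uw} give
\[
\|u-v\|_{L^1(B_1)}\leq C\left(K^{-\gamma_1/2}+\tau+(\tau K^m)^{1/2}\right).
\]
We choose $K=K_0\delta^{-\beta/(12m)}$. Then $\tau\leq\tau K^m\leq C\delta^{\beta/6}$, and \eqref{eq:approx} follows. \qed

\section{Proofs of the main results}\label{sec:proofs}

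\subsection{Proof of Theorem~\ref{th:abs} in dimension $d\leq 9$}

Let $u$ be a stable solution in $B_8$, and assume $\delta_a(1)\leq\delta_0\leq 1/2$. Proposition~\ref{pr:approx}, with $\delta=2\delta_0$ and a suitable $a^*$, provides a function $v$, which satisfies $\omega(v;1)\leq C\omega(u;8)$. We subtract a constant from $v$, make the linear change of variables that turns $L_*$ into $-\Delta$, and apply Theorem~\ref{th:cfrs}. This gives $\omega(v;\rho)\leq C\rho^{\alpha_0}\omega(u;8)$ for $\rho\leq 1$. Hence, for $\theta\leq 1/8$,
\[
\omega(u;8\theta)\leq C\left(\theta^{\alpha_0}+\theta^{-d}\delta_0^\gamma\right)\omega(u;8).
\]
We choose $\theta$, and then $\delta_0$, so that the factor on the right-hand side is at most $\theta^\alpha$. After rescaling, we obtain
\[
\omega(u;\theta\rho)\leq\theta^\alpha\omega(u;\rho)\quad\text{whenever}\quad r\leq\theta\rho<\rho\leq R,
\]
since then $\rho/8\in[r,R]$. Iterating from $\rho=R$, and using \eqref{eq:trivial} at the last step, proves Assertion 1.

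\subsection{Proof of Theorem~\ref{th:abs} in dimension $d\geq 10$}

Let $b=-\alpha=\frac d2-2-\sqrt{d-1}\geq 0$. For a smooth function $v$, we write $\hat v(t,\theta)=v(e^t\theta)$, $\theta\in S^{d-1}$, and
\[
E[v](t)=e^{2bt}\int_{S^{d-1}}\left(\sqrt{d-1}\,(\partial_t\hat v)^2+|\nabla_\theta\hat v|^2\right)d\theta .
\]
We first rewrite \eqref{eq:cfrs} for radial test functions of critical homogeneity. Such test functions are used in \cite{DF,PZZ}.

\begin{lemma}\label{lm:mono}
Let $v$ be a smooth stable solution of $-\Delta v=g(v)$ in $B_\rho$, with $g$ smooth. Let $\zeta$ be a bounded Lipschitz function on $\RR$, with support in $]-\infty,\ln\rho[$. Then
\[
\int\left((\zeta^2)'-\zeta'^2\right)E[v]\,dt\leq 0 .
\]
\end{lemma}

\begin{proof}
Since $E[v](t)=O(e^{2t})$ at $-\infty$, we may assume that $\zeta$ has compact support. Let $P(t)=\int(\partial_t\hat v)^2d\theta$ and $Z(t)=\int|\nabla_\theta\hat v|^2d\theta$. For $\eta=|x|^{1-d/2}\psi(\ln|x|)$, inequality \eqref{eq:cfrs} reads
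\[
\int(\psi^2)'\left(Z+\frac{d-4}2P\right)+\frac{(d-2)(10-d)}4\psi^2P-\psi'^2P\ dt\leq 0 .
\]
We take $\psi=e^{bt}\zeta$. Since $b^2-(d-4)b=\frac14(d-2)(10-d)$, the terms in $\zeta^2P$ cancel, and
\[
\int e^{2bt}\left((\zeta^2)'\bigl(Z+\sqrt{d-1}\,P\bigr)+2b\zeta^2Z-\zeta'^2P\right)dt\leq 0 .
\]
It remains to note that $b\geq 0$ and $e^{2bt}P\leq E[v]$.
\end{proof}

\begin{proof}[Proof of Assertion 2]
Constants $C$ may now depend on $\nu$ and $C_*$. They do not depend on the large parameter $T$, which is fixed at the end.

\medskip
\noindent\underline{Step 1: choice of the scales.} We replace $u$ by $u\circ(a^*)^{1/2}$ and $R$ by $\sqrt\mu\,R$. This affects the values of $\omega$ and the radii only by bounded factors. By Proposition~\ref{pr:approx} and \ref{A3}, there exist $\kappa>0$, $C_3\geq 1$ and $\rho_0$ with the following property. For $\rho_0\leq\rho\leq R/C_3$, there is a smooth stable solution $v^\rho$ of $-\Delta v^\rho=g^\rho(v^\rho)$ in $B_\rho$, with $g^\rho\in\CC$ smooth, such that
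\begin{equation}\label{eq:rho}
\fint_{B_\rho}|u-v^\rho|\leq C\rho^{-\kappa}\omega(u;C_3\rho).
\end{equation}
Let $W(t)=e^{bt}\omega(u;e^t)$. We may assume $W(\ln R)=1$, and we have to prove $W\leq C$ on $[0,\ln R]$.

Define $\lambda>1$ by $d(\lambda^2-1)=\kappa/2$, and set $t_*=\ln(R/C_3)-2$. Let $T\geq\ln\rho_0$ be such that $T\geq 2$ and $(\lambda-1)T\geq 2$. If $t_*<\lambda T$, the result follows from \eqref{eq:trivial} once $T$ is fixed. Otherwise, there exist $J\geq 1$ and times
\[
t_1<\dots<t_{J+1}=t_*,\qquad t_{j+1}=\lambda t_j,\qquad T\leq t_1<\lambda T .
\]
For $1\leq j\leq J$, we let $v_j=v^\rho$ with $\rho=e^{t_{j+1}+2}$, and $E_j=E[v_j]$. We define $E=E_1$ on $]-\infty,t_2[$, and $E=E_j$ on $[t_j,t_{j+1}[$. The two quantities
\[
M=\sup_{t_1\leq t\leq\ln R}W(t),\qquad S=\sup_{t\leq t_*}\int_{t-1}^tE
\]
are finite. We are going to bound each of them in terms of the other.

\medskip
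\noindent\underline{Step 2: consecutive approximations have close energies.} Assume that
\begin{equation}\label{eq:window}
t_1\leq t\leq t_{j+1}\leq\lambda^2t .
\end{equation}
Then \eqref{eq:rho}, $b\geq 0$ and the choice of $\lambda$ give
\begin{equation}\label{eq:close}
e^{bt}\fint_{B_{e^{t+2}}}|u-v_j|\leq CMe^{d(t_{j+1}-t)-\kappa t_{j+1}}\leq CMe^{-\kappa t/2}.
\end{equation}
In particular, $e^{bt}\omega(v_j;e^{t+2})\leq CM$. By Corollary~\ref{cor:w1p}, the function $v_{j,t}=M^{-1}e^{bt}v_j(e^t\,\cdot)$ satisfies
\begin{equation}\label{eq:vjt}
\|\nabla v_{j,t}\|_{L^p(B_2)}+\|\Delta v_{j,t}\|_{L^1(B_2)}\leq C .
\end{equation}
For $j=J$ and $t=t_*$, the same argument applies with $W(\ln R)=1$ in place of $M$. Since $t_J\leq t_*-2$, this shows that
\begin{equation}\label{eq:top}
\int_{t_*-2}^{t_*}E\leq C .
\end{equation}

Now let $j<J$ and $t\in[t_j,t_{j+1}]$. Then \eqref{eq:window} holds for both $j$ and $j+1$. Set $z=v_{j,t}-v_{j+1,t}$ and $\ell=e^{-\kappa t/4}$. By \eqref{eq:close}, $\|z\|_{L^1(B_2)}\leq C\ell^2$, so that $|\{|z|\geq\ell\}\cap B_2|\leq C\ell$. We multiply $\Delta z$ by $\max(-\ell,\min(z,\ell))$ times a cut-off function, and integrate by parts. With \eqref{eq:vjt}, this gives the first of the two bounds
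\[
\int_{B_1\cap\{|z|<\ell\}}|\nabla z|^2\leq C\ell,\qquad\int_{B_1\cap\{|z|\geq\ell\}}|\nabla z|^2\leq C\ell^{1-2/p}.
\]
The second one follows from \eqref{eq:vjt} and the H\"older inequality. Since $E[v]$ is quadratic in $\nabla v$, we deduce that $\int_{t-1}^t|E_j-E_{j+1}|\leq CM^2e^{-\kappa_1t}$ for some $\kappa_1>0$. Summing over unit intervals,
\begin{equation}\label{eq:mismatch}
\sum_{j=1}^{J-1}\int_{t_j}^{t_{j+1}}|E_j-E_{j+1}|\leq CM^2e^{-\kappa_1T}.
\end{equation}

\medskip
\noindent\underline{Step 3: gluing, and bound on $S$.} We use a quadratic partition of unity, as in the IMS localization formula for Schr\"odinger operators. Let $\phi_1=1$ on $]-\infty,t_1]$ and $\phi_J=1$ on $[t_J,+\infty[$. On $[t_j,t_{j+1}]$, for $j<J$, let
\[
\phi_j(t)=\cos\left(\frac\pi2\,\frac{t-t_j}{t_{j+1}-t_j}\right),\qquad
\phi_{j+1}(t)=\sin\left(\frac\pi2\,\frac{t-t_j}{t_{j+1}-t_j}\right).
\]
The functions $\phi_j$ vanish elsewhere. Then $\sum_j\phi_j^2=1$ and $\sum_j\phi_j'^2\leq Ct^{-2}\mathbf 1_{t\geq T}$. For any Lipschitz function $\zeta$,
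\[
\sum_j\Bigl(\bigl((\zeta\phi_j)^2\bigr)'-\bigl((\zeta\phi_j)'\bigr)^2\Bigr)=(\zeta^2)'-\zeta'^2-\zeta^2\sum_j\phi_j'^2 .
\]
Assume that $|\zeta|\leq 1$, $|\zeta'|\leq 1$, and $\zeta=0$ on $[t_*,+\infty[$. We apply Lemma~\ref{lm:mono} to $v_j$ and $\zeta\phi_j$, and sum over $j$. The cost of replacing each $E_j$ by $E$ is controlled by \eqref{eq:mismatch}. Hence
\[
\int\left((\zeta^2)'-\zeta'^2\right)E\leq C\int_T^{t_*}\frac{E(t)}{t^2}\,dt+CM^2e^{-\kappa_1T}\leq\frac{CS}T+CM^2e^{-\kappa_1T}.
\]
Given $s\leq t_*-1$, we choose $\zeta(t)=\min\bigl(e^{t-s},1,(t_*-t)_+\bigr)$. Using \eqref{eq:top} on $[t_*-1,t_*]$, we find
\[
\int_{-\infty}^se^{2(t-s)}E(t)\,dt\leq C+\frac{CS}T+CM^2e^{-\kappa_1T}.
\]
We take the supremum over $s$, and use \eqref{eq:top} again for $s\in[t_*-1,t_*]$. For $T$ large, the term $CS/T$ can be absorbed, and
\begin{equation}\label{eq:S}
S\leq C+CM^2e^{-\kappa_1T}.
\end{equation}

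\medskip
\noindent\underline{Step 4: bound on $M$.} Let $1\leq j\leq J$ and $t\in[t_j,t_{j+1}]$. Set $k=d-2-2b=2+2\sqrt{d-1}$. By the Poincar\'e inequality,
\[
e^{2bt}\omega(v_j;e^t)^2\leq Ce^{-kt}\int_{B_{e^t}}|\nabla v_j|^2\leq C\int_{-\infty}^te^{k(s-t)}E_j(s)\,ds .
\]
If $j=1$, then $E_1=E$ in this integral, which is thus at most $CS$. If $j\geq 2$, the contribution of $[t_{j-1},t]$ is at most $CS+CM^2e^{-\kappa_1T}$, by \eqref{eq:mismatch}. The contribution of $]-\infty,t_{j-1}]$ is at most $CM^2e^{-k(t-t_{j-1})}\leq CM^2e^{-k(\lambda-1)T}$, by \eqref{eq:vjt} at time $t_{j-1}$. Together with \eqref{eq:close}, this gives
\[
W(t)^2\leq CS+CM^2e^{-\kappa_2T}\quad\text{for }t\in[t_1,t_*],
\]
for some $\kappa_2\in\,]0,\kappa_1]$. On $[t_*,\ln R]$, we have $W\leq C$ by \eqref{eq:trivial}. Inserting \eqref{eq:S}, we obtain $M^2\leq C+CM^2e^{-\kappa_2T}$. We now fix $T$ large, and conclude that $M\leq C$. Since $t_1<\lambda T$, \eqref{eq:trivial} extends the bound to $[0,t_1]$.
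\end{proof}

\begin{proof}[Proof of Assertion 3]
Let $m=\inf_{\RR^d}u$. By \eqref{eq:harnack},
\[
\omega(u;R)\leq\fint_{B_R}(u-m)\leq C\Bigl(\inf_{B_R}u-m\Bigr)\mathop{\longrightarrow}_{R\to+\infty}0 .
\]
In both cases of the statement, \eqref{eq:decayabs} holds with $\alpha\geq 0$ for all large $r$ and all $R\geq r$. Letting $R\to+\infty$ gives $\omega(u;r)=0$ for all large $r$, and $u$ is constant.
\end{proof}

\subsection{Application to periodic media: proof of Theorem~\ref{th:per}}

Let $a^*$ be the homogenized matrix of $a^{per}$. It is symmetric and satisfies \eqref{eq:ell}. The periodic correctors $\chi_i$ and their skew-symmetric flux potentials $\sigma_i$ belong to $H^1_{\rm loc}(\RR^d)$, see \cite[Chapter 1]{JKO}. For $x\in\RR^d$ and $r\geq 1$, the functions $r^{-1}\chi_i(x+r\,\cdot)$ and $r^{-1}\sigma_i(x+r\,\cdot)$ have norm at most $C/r$ in $L^2(B_1)$. Moreover, $\|\widetilde a(x+r\,\cdot)\|_{L^1(B_1)}\leq Cr^{-d/q}$. By Assertions 2 and 3 of Lemma~\ref{lm:delta}, $a(x+\cdot)$ satisfies \ref{A3}, hence \ref{A2}, with constants independent of $x$.

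By scaling, it suffices to prove \eqref{eq:decay} for $\varepsilon=1$. If $d\geq 10$, this is Assertion 2 of Theorem~\ref{th:abs}. If $d\leq 9$, there exists $r_0\geq 1$, independent of $x$, such that $\delta_{a(x+\cdot)}\leq\delta_0$ on $[r_0,+\infty[$. We use Assertion 1 of Theorem~\ref{th:abs} on that interval, and \eqref{eq:trivial} on $[1,r_0]$. The Liouville property is Assertion 3 of Theorem~\ref{th:abs}.

Assume finally that $d\leq 9$ and that $a$ is uniformly continuous. We compare $a(x+r\,\cdot)$ with the constant matrix $a(x)$, using Assertion 2 of Lemma~\ref{lm:delta}. After increasing $r_0$, we find that $\delta_{a(x+\cdot)}\leq\delta_0$ also on $]0,1/r_0]$. Theorem~\ref{th:abs} applies on this interval too, and \eqref{eq:trivial} covers $[1/r_0,r_0]$. Hence \eqref{eq:decay} holds for all $0<r\leq R$ and all $\varepsilon>0$. Campanato's characterization of H\"older spaces gives \eqref{eq:holder}. \qed

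\subsection{Nonconvex nonlinearities: proof of Theorem~\ref{th:counter}}

We trap the reaction in a poorly conducting inclusion. The mechanism is related to the stable patterns of Matano \cite{Matano} in dumbbell domains.

Let $a_\infty$ be a smooth radial function with $\mu\leq a_\infty\leq 1$, equal to $\mu$ in $B_{3/2}$ and to $1$ outside $B_2$. For an integer $N\geq 5$, let $a_N$ be the $N\ZZ^d$-periodic function that coincides with $a_\infty$ in $[-N/2,N/2]^d$. For $5\leq N\leq\infty$, let $G_N$ be the Green operator of $-\div(a_N\nabla\cdot)$ in $\RR^d$. Its kernel is comparable to $|x-y|^{2-d}$, with constants depending only on $d$ and $\mu$, see \cite{LSW}. We set
\[
\underline w_N=G_N\mathbf 1_{B_1}\leq\overline w_N=G_N\mathbf 1_{B_2}\leq C(1+|x|)^{2-d}.
\]
For $N=\infty$ these functions are radial, and a direct integration gives
\[
\overline w_\infty\leq\frac4{d(d-2)}\ \text{ outside }B_2,\qquad
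\underline w_\infty\geq\frac1{d\mu}\int_1^{3/2}r^{1-d}\,dr\ \text{ in }B_1 .
\]
We fix $\mu$ so small that the second constant exceeds the first. As $N\to\infty$, we have $\underline w_N\to\underline w_\infty$ and $\overline w_N\to\overline w_\infty$ uniformly in $\RR^d$. Indeed, these sequences are equicontinuous and decay uniformly, and the maximum principle identifies their limits. We may thus fix a finite $N$, which we drop from the notation, such that
\[
s_0=\sup_{\RR^d\setminus B_2}\overline w<s_1=\inf_{B_1}\underline w .
\]

Let $f$ be smooth and nondecreasing, with $f=0$ on $]-\infty,s_0]$ and $f=1$ on $[s_1,+\infty[$. Then $f(\underline w)\geq\mathbf 1_{B_1}$ and $f(\overline w)\leq\mathbf 1_{B_2}$. The sequence defined by $u_0=\underline w$ and $u_{j+1}=Gf(u_j)$ therefore increases to a smooth solution $u\leq\overline w$ of \eqref{eq:main}. Since $f(\underline w)$ is continuous, it exceeds $\mathbf 1_{B_1}$ on a set of positive measure. Hence $u\geq u_1>\underline w>0$ everywhere.

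Suppose that \eqref{eq:stable} fails. Then $L-f'(u)$ has a negative first Dirichlet eigenvalue $\lambda_1$ in some ball. The positive eigenfunction $\varphi$, extended by zero, satisfies $L\varphi\leq(f'(u)+\lambda_1)\varphi$ in $\RR^d$. For small $t>0$, the function $\widetilde u=u-t\varphi$ then satisfies $\widetilde u\geq\underline w$ and $L\widetilde u\geq f(\widetilde u)$. The maximum principle gives $\widetilde u\geq Gf(\widetilde u)$, hence $u_j\leq\widetilde u$ for all $j$ by induction. This contradicts $u_j\to u$. Thus $u$ is stable, and a dilation reduces the period to $1$.

The solution $u$ is positive and nonconstant, so that the Liouville property fails. We have $\omega(u;R)\leq CR^{2-d}$, while $-\alpha<d-2$, so that \eqref{eq:decay} fails as $R\to+\infty$. Finally, $u(\cdot/\varepsilon)$ tends to $0$ in $L^1(B_1)$ but not in $L^\infty(B_{1/2})$, so that \eqref{eq:holder} fails as well. \qed

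\end{document}
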